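# The AMU conjecture for pseudo-Anosov classes of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a pseudo-Anosov mapping class of a closed surface, with mapping torus $M_f$. We prove that the spectral radius of $f$ in the level $r$ quantum $SO(3)$ representation, at the root of unity of Chen and Yang, is $\exp(r\,\mathrm{Vol}(M_f)/4\pi+o(r))$.

As an application, $f$ has infinite order at every large odd level. This is the conjecture of Andersen, Masbaum and Ueno for pseudo-Anosov classes of closed surfaces. We also show that every closed hyperbolic 3-manifold has a finite cover whose Turaev–Viro invariants have upper growth rate equal to its volume.

## 1 Introduction

For odd $r\ge5$, let $TV_r(M)$ be the $SO(3)$ Turaev–Viro invariant of a compact 3-manifold at the root $e^{2\pi i/r}$. Chen and Yang predicted that its growth measures volume.

**Conjecture 1.1** ([CY18]). *If $M$ is hyperbolic, then $\lim_r\frac{2\pi}{r}\log TV_r(M)=\mathrm{Vol}(M)$.*

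This is known for the figure-eight knot and the Borromean rings [DKY18], for hyperbolic fillings of the figure-eight knot [Oht18, WY20], and for fundamental shadow link complements [BDKY22]. Kumar [Kum20] realized many of the latter by links in $S^3$, and Shen [She26] treated their long integral fillings. Here we determine the growth rate for an arbitrary closed hyperbolic surface bundle, up to cyclic covers of bounded degree.

### 1A Growth of eigenvalues

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$. Let $\rho_r$ be the $SO(3)$ quantum representation of $\mathrm{Mod}(\Sigma)$ at $A=e^{\pi i/r}$, normalized so that $|\det\rho_r|=1$. Write $\mathrm{sr}$ for spectral radius.

**Theorem 6.1.** *For every pseudo-Anosov $f\in\mathrm{Mod}(\Sigma)$ there is an integer $n_0$ such that*
$$\lim_{r\to\infty}\frac{4\pi}{r}\log \mathrm{sr}\,\rho_r(f)=\lim_{r\to\infty}\ \max_{1\le n\le n_0}\frac{2\pi}{nr}\log TV_r(M_{f^n})=\mathrm{Vol}(M_f).$$

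### 1B Applications to quantum representations

**Conjecture 1.2** ([AMU06]). *A pseudo-Anosov class has infinite order in the quantum representation at every large level, for some coloring of the boundary.*

The conjecture holds for the four-holed sphere [AMU06] and the one-holed torus [San12]. Further examples on surfaces with boundary appear in [EJ16, MS21, DK19, Kum20]. Detcherry and Kalfagianni [DK19] showed that it follows from Conjecture 1.1. The first examples on closed surfaces are due to Detcherry [Det26], who treats the derived subgroup of the Johnson kernel at prime levels.

**Theorem 7.1.** *Conjecture 1.2 holds for every pseudo-Anosov class of $\Sigma$, at all large odd levels and every primitive $2r$-th root of unity.*

**Corollary 7.2.** *Every closed hyperbolic 3-manifold has a finite cover $M$ with $\limsup_r\frac{2\pi}r\log TV_r(M)=\mathrm{Vol}(M)$.*

We do not prove that one can take $n_0=1$, which would be Conjecture 1.1 for $M_f$. Nor do we treat reducible classes.

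The proof has three parts. First we compare state sums at nearby levels and bound their growth by volumes of representations. This is suggested by the factorization of state integrals and by quantum modularity [GK15, GZ24]. It uses the flat connections of [KR05] and the octahedra of [Thu99, CM13].

Second, the vacuum block of the $(2,r)$ Virasoro minimal model gives a subharmonic function on Teichmüller space. The maximum principle then turns the sharp upper bound for norms into a lower bound. The model for this step is the estimate of Lyapunov exponents in [EKMZ18].

Third, large norms could still come from long Jordan blocks. We exclude these by an approximate form of Kashiwara's lemma for the Weyl algebra and a dimension count.

Section 2 contains background. Section 3 compares levels, and Section 4 proves the volume inequalities. Section 5 estimates norms, Section 6 passes to traces, and Section 7 gives the applications.

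## 2 Preliminaries

The letters $C,c$ denote positive constants independent of $r$. Put
$$d=3g-3,\quad h=A-1,\quad v=A^2,\quad q=A^4,\quad (q)_k=\prod_{j=1}^k(1-q^j).$$
For $0\le k<r$ we have $\log|(q)_k|=O(r)$. We fix a pseudo-Anosov $f$ and put $\mathbf V=\mathrm{Vol}(M_f)$.

### 2A Skein algebras

Let $H$ be a handlebody bounded by $\Sigma$, obtained by thickening a planar trivalent graph. The space $V_r$ of [BHMV95] has a basis $e_k$ of admissible even colorings, so $\dim V_r=O(r^d)$. The TQFT form is diagonal in this basis, with entries of modulus $e^{O(r)}$. The norm $\|\cdot\|$ makes the basis orthonormal. Recall that $TV_r(M_\psi)=|\mathrm{tr}\,\rho_r(\psi)|^2$.

Let $\Sigma^\circ$ be $\Sigma$ minus a disc. Its skein algebra acts on $V_r$ and is filtered by *height*, the intersection number with an ideal triangulation. The leading term of a product of multicurves is a power of $A$ times the multicurve with the summed normal coordinates [FKL19].

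Hence this algebra is generated by finitely many simple curves. Its *even* subalgebra, spanned by multicurves that are null-homologous mod 2, is generated by finitely many multicurves. In both cases the generators satisfy
$$\Gamma_j\Gamma_i=A^{a_{ij}}\Gamma_i\Gamma_j+h\cdot(\text{words of lower height}).\tag{2.1}$$
Relations of this form persist when constants are subtracted from the generators.

At $A=1$, skeins are functions of twisted flat $SL_2$ connections. The even skein algebra of $\Sigma$ becomes the coordinate ring of the variety $\mathcal X$ of liftable $PSL_2(\mathbb C)$ characters. The bracket $h^{-1}[\,,]$ becomes a nonzero multiple of Goldman's [Bar99, BFK99, PS00].

**Lemma 2.1.** *Consider rules $y_jy_i\to\epsilon y_iy_j+\sum c_ww$ for $j>i$, with $|\epsilon|=1$ and words $w$ of bounded length. Give words positive multiplicative weights such that $\sum|c_w|\mathrm{wt}(w)\le\vartheta\,\mathrm{wt}(y_iy_j)$. If $\vartheta n$ is small enough, applying a rule to a word of length at most $n$ does not increase the $\ell^1$ norm with weights $\mathrm{wt}(w)e^{\mathrm{inv}(w)/n}$. Here $\mathrm{inv}$ counts inversions.*

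*Proof.* The first term has one inversion fewer, and the others have at most $Cn$ more. The norm is therefore multiplied by at most $e^{-1/n}+C\vartheta\le1$. ∎

**Lemma 2.2.** *There are fixed simple curves $\gamma_1,\dots,\gamma_a$ such that every $e_k$ is a combination of vectors $\gamma_1^{n_1}\cdots\gamma_a^{n_a}e_0$, with $n_i=O(r)$ and coefficient sum $e^{O(r)}$.*

*Proof.* An ordered product of generators for the planar surface gives a unit times $e_k$, plus lower colorings. Project onto $e_k$ with Lagrange polynomials in the meridians of the edges. These have degree $O(r)$ and coefficients of size $e^{O(r)}$. ∎

### 2B Volumes of representations

Extend the signed volume of geodesic tetrahedra multilinearly to probability measures on $\overline{\mathbb H}{}^3$. The result, $\mathrm{vol}$, is a cocycle bounded by the volume $v_3$ of a regular ideal tetrahedron. On ideal points it is the Bloch–Wigner function $D$ of the cross-ratio.

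Let $W$ be a compact oriented 3-manifold bounded by tori and by copies of $\Sigma$ carrying a fixed one-vertex triangulation. Let $\chi$ be a representation in which each torus group fixes an ideal point. Cone off the tori and triangulate. Assign such fixed points to the cone vertices and probability measures to the other vertices, equivariantly, and sum $\mathrm{vol}$.

By the cocycle identity, the sum $\mathrm{vol}(\chi)$ depends only on $\chi$ and on the measures on the copies of $\Sigma$, which we call *decorations*. Changing a decoration changes it by a bounded amount. It is additive under gluing, and it is unchanged by a Dehn filling over which $\chi$ extends.

### 2C Renormalized volume

Let $V_R(X,Y)$ be the renormalized volume of the quasi-Fuchsian manifold $Q(X,Y)$, and let $\omega_{WP}=\sum d\ell_i\wedge d\tau_i$. We use the following facts [TT03, KS08, Sch13, KM18].

- **(V1)** The differential of $V_R(\cdot,Y)$ is the Bers Schwarzian. This function is uniformly Weil–Petersson Lipschitz, and $i\partial\bar\partial V_R(\cdot,Y)=\frac14\omega_{WP}$.
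- **(V2)** The ends of $Q(X,Y)$ contain embedded surfaces, uniformly bi-Lipschitz to $X$ and $Y$, that enclose volume $V_R(X,Y)+O(1)$.
- **(V3)** $V_R(f^nX,X)/n\to\mathbf V$.

To fix normalizations: near the diagonal $V_R$ has quadratic part $\frac14\int|\mu|^2dA$, and $\omega_{WP}$ is twice the Kähler form of $\int|\mu|^2dA$. We fix a base point $X$.

## 3 Growth rates and volumes of representations

Let $M=H\cup_\psi\overline H$. A *stack* is a finite family of simple curves $\gamma_i$ on distinct parallel copies of the Heegaard surface. Put $x_i=-\gamma_i$, so that a polynomial in the $x_i$ is a skein in $M$.

Fix nonconstant polynomials $p_j$, among them all the $x_i$. Fix $C^1$ functions $\omega_j$ on $[0,\infty)$ with $\omega_j(0)=0$. We require $e^{\omega_j'}$ to be eventually constant and eventually at least $2\max_{x_i\in[-2,2]}|p_j|$. For a formal monomial $F=\prod p_j^{k_j}$ put
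$$\|F\|=\exp\Big(r\sum_j\omega_j(k_j/r)\Big),$$
and extend this as an $\ell^1$ norm.

Let $\mathcal A$ be the stack of generators $\Gamma_j$ of the skein algebra of $\Sigma^\circ$, placed in order next to $H$. Let $W$ be the exterior of the two stacks.

**Theorem 3.1.** *Suppose that*
$$0<\xi<\limsup_r\frac1r\log\sup_F\frac{|RT_r(M,F)|}{\|F\|}.$$
*Then there are numbers $s_j\ge0$ and a twisted flat connection $\chi$ on $W$ with the following properties. Terms with $s_j=0$ are omitted from all sums.*

1. *$|p_j(\chi)|\le e^{\omega_j'(s_j)}$, with equality if $s_j>0$.*
2. *If $C_i$ is the holonomy along $\gamma_i$, then its meridian has projective holonomy $\exp(\pm2\pi i\sigma_i(C_i-C_i^{-1}))$, where $\sigma_i=\sum_js_j\partial_{x_i}\log p_j$.*
3. *$\xi\le\frac1{4\pi}\mathrm{vol}(\chi)+\sum_j\varepsilon_j$, where $x_i=z_i+z_i^{-1}$ and*
$$\varepsilon_j=s_j\omega_j'(s_j)-\omega_j(s_j)-s_j\sum_i\log|z_i|\ \mathrm{Re}\big((z_i-z_i^{-1})\partial_{x_i}\log p_j\big).$$

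**Remark 3.2.** Let $p=\pm x_{i_1}\cdots x_{i_a}-b$. The last sum is nonnegative if $b=0$, or if $|p|$ is large in terms of $a$ and $b$. Indeed, with $z=e^u$ its terms are $\mathrm{Re}\,u\cdot\mathrm{Re}((1+b/p)\tanh u)$. For large $|p|$ these are at least $\frac12|\mathrm{Re}\,u|-C$, while $\sum|\mathrm{Re}\,u|\ge\log|p+b|-C$.

Give the curves of $\mathcal A$ the constant slopes $e^{\omega'}=R_0^{\mathrm{height}(\Gamma_j)}$, with $R_0\ge4$ chosen below. This can only increase the supremum, and the new terms $\varepsilon_j$ are nonpositive. So we regard $\mathcal A$ as part of the data. In this section constants may depend on all the data.

### 3A The state sum

Present $M$ by surgery on a link $L$ such that each $\gamma_i$ is the 0-framed meridian of a component $L_i$. Then $W$ is obtained from the exterior of $L$ by filling the other components. We use variables $x_i$ for their meridians too. Write $L$ as a closed braid with connected diagram.

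We use $U_v(\mathfrak{sl}_2)$ with $v^{1/2}=-A$. Let $\mathsf e,\mathsf f$ be the Chevalley generators multiplied by $v-v^{-1}$. For $1\le2j+1<r$, read the spin $j$ and the weights $\mu$ in $\mathbb Z/r$, and put $z=vq^j$. Then
$$\mathsf Kb_\mu=q^\mu b_\mu,\qquad \mathsf eb_\mu=(1-q^{j-\mu})b_{\mu+1},\qquad \mathsf fb_\mu=z^{-1}(1-q^{j+\mu})b_{\mu-1},$$
$$\mathcal R=q^{\mu\otimes\mu}\sum_n\frac{(-1)^nv^{n^2}}{(q)_n}\mathsf e^n\otimes\mathsf f^n,\qquad \mathcal R^{-1}=\sum_n\frac{v^n}{(q)_n}(\mathsf e^n\otimes\mathsf f^n)\,q^{-\mu\otimes\mu}.\tag{3.1}$$

Cut the braid by a horizontal line between each two consecutive crossings. Call the intersection points *sites*. An *insertion* $u$ consists of a monomial $\mathsf f^b\mathsf K^m\mathsf e^a$ at each site and a monomial in the $z_i^{\pm1}$ and $x_i$.

Let $I_r(u,F)$ be the surgery state sum over all spins, with $u$ inserted and with the factor $F$ evaluated at $x_i=z_i+z_i^{-1}$. We omit normalizing constants, whose logarithms are $O(\log r)$. The module of dimension $r-1$ is invertible and transparent, with twist 1. So $I_r(1,F)$ is $RT_r(M,F)$ up to such a constant.

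Termwise estimation gives
$$|I_r(u,F)|\le e^{Cr+C\deg u-c\deg F}\|F\|,\tag{3.2}$$
with constants independent of $R_0$. Here curves of $\mathcal A$ are counted with their heights. For $\deg u\le r$, only monomials with $\deg F\le C_1r$ will therefore matter.

Choose $R_0$ so that Lemma 2.1 applies to (2.1) up to height $2C_1r$. This is possible because $\vartheta\le C/(rR_0)$. In this range, multiplying the stack $\mathcal A$ by a fixed skein is a bounded operation.

We need Alekseev's algebra $\mathcal G$, which is the stated skein algebra of the punctured disc [Ale94, Fai20]. It is a flat deformation of the functions on a power of $SL_2$, generated by the entries of one matrix for each meridian. It is a $U_v$-module algebra, and braids act on it by automorphisms. Elements of $\mathcal G$ can thus be inserted on any horizontal line and moved to any other.

Inserting a word of length $n$ computes a coordinate of the invariant vector of $n$ spin $\frac12$ arcs ending on a base ball. When $2n<r-1$, this vector is determined by the semisimplified category. It is then invariant under handle slides, and its summands are invariant under $z_i\mapsto z_i^{-1}$.

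Up to powers of $v$, the meridian of the leftmost strand has matrix
$$\begin{pmatrix}\mathsf K+\mathsf{fe}&\mathsf f\\ \mathsf K^{-1}\mathsf e&\mathsf K^{-1}\end{pmatrix}.\tag{3.3}$$
The loop around the first $j$ strands is given by the iterated coproduct. Call its entry $(\mathsf K_1\cdots\mathsf K_j)^{-1}$ a *corner element*. By induction on $j$, each $\mathsf K^{\pm1},\mathsf e,\mathsf f$ lies in $\mathcal G$ after multiplication by a monomial in corner elements.

Add cancelling pairs of crossings so that each generating meridian is leftmost on some line. List, in the order of the lines, all corner elements, the entries $\mathsf f$ and $\mathsf K^{-1}\mathsf e$ of these meridians, and the $x_i$. This *standard list* generates $\mathcal G$. Its ordered monomials are insertions, up to powers of $v$.

### 3B Bounds for insertions

Put $\mathcal M_r=\max(1,\sup_F|I_r(1,F)|/\|F\|)$.

**Lemma 3.3.** *Every word $w$ of length $n$ in $\mathcal G$ satisfies $|I_r(w,F)|\le C^n\mathcal M_r\|F\|$.*

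*Proof.* By (3.2), we may assume $n\le cr$ and $\deg F\le C_1r$. The tangle representing $w$ follows a fixed graph, with $O(n)$ parallel strands along each edge and $O(n^2)$ crossings at the vertices. We push this graph into a layer $\Sigma^\circ\times I$ between $H$ and $\mathcal A$, passing the curves $\gamma_i$ one at a time.

For one strand crossing $\gamma_i$, the copies of $x_i$ on its two sides are
$$x_i^\pm=A^{\pm1}\mathsf w+A^{\mp1}\mathsf w^{-1},\tag{3.4}$$
where $-\mathsf w$ makes the strand run once along $\gamma_i$. Thus $\mathsf w^2=Ax_i^-\mathsf w-A^2$ and $x_i^+-x_i^-=O(1/r)$. Binomial expansion gives $F(x_i^+)=F_0(x_i^-)+F_1(x_i^-)\mathsf w$ with
$$\|F_0\|+\|F_1\|\le(1+C/r)^{\deg F}\|F\|\le C\|F\|.$$
There are $O(n)$ such passages, and the resulting tangles again follow a fixed graph.

Now slide all vertices and crossings into the base ball. A crossing of spin $\frac12$ strands has norm $1+O(1/r)$, so the operator in the ball has norm $e^{O(n+n^2/r)}$. It remains to bound the vector $\tau\in\mathcal W^{\otimes j}$ of values on all words of length $j=O(n)$ in the generating arcs of $\Sigma^\circ$. Here $\mathcal W=M_2(\mathbb C)^{2g}$.

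The exchange relations of these arcs are homogeneous and quadratic. So $\tau$ is fixed by an $O(1/r)$ perturbation of each adjacent flip, and any transposition moves it by $O(j/r)\|\tau\|$. Since $\tau$ is $U_v$-invariant, each classical $\mathfrak{sl}_2$ generator sends it to a vector of norm $O(j^2/r)\|\tau\|$.

We claim that for $j_0\le j\le cr$, contracting the last factors of $\tau$ with one of finitely many invariant tensors leaves norm at least $c\|\tau\|$. Otherwise take counterexamples with $j\to\infty$ and $j/r\to0$. The marginals of $\tau/\|\tau\|$ subconverge to a symmetric Bose state. By the de Finetti theorem [HM76], this state is a mixture of tensor powers of unit vectors in $\mathcal W$.

The total spin is $o(j)$, so almost all these unit vectors are zeros of the moment map. By the Kempf–Ness theorem they lie outside the null cone. Some generator of the invariant ring is therefore nonzero on a set of them of positive measure. This proves the claim.

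Such a contraction closes the last arcs into a skein adjacent to $\mathcal A$, which is absorbed into $F$ at bounded cost. For $j<j_0$, the complete contractions determine $\tau$ with bounded constants. Induction on $j$ finishes the proof. ∎

Let $T=o(r)$ be a positive integer. Let $\mathcal K$ be the set of ordered monomials in the standard list with all exponents at most $C_3T$ and all corner exponents at least $C_2T$. We measure distances between insertions by their exponent vectors, in the $\ell^1$ norm.

**Lemma 3.4.** *For suitable $C_2,C_3$ the following hold.*

*(a) If $\mathrm{dist}(u,\mathcal K)\le T$, then $|I_r(u,F)|\le e^{CT}\mathcal M_r\|F\|$.*

*(b) If $\mathcal M_r>1$, then $|I_r(u,F)|\ge e^{-CT}\mathcal M_r\|F\|$ for some $u\in\mathcal K$ and some $F$.*

*Proof.* (a) For large $C_2$, the site part of $u$ is a combination of words of length $O(T)$ in $\mathcal G$, with coefficient sum $e^{O(T)}$. We may then symmetrize $z_i^m$ to a Chebyshev polynomial in $x_i$ and apply Lemma 3.3.

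(b) Let $F$ attain $\mathcal M_r$ and put $\phi=I_r(\cdot,F)$. Then $|\phi(w)|\le C^{|w|}|\phi(1)|$.

For any fixed list $c_1,\dots,c_J$ in $\mathcal G$, moving one letter to the right gives
$$c^{\mathbf k+e_a}=c^{\mathbf k}c_a+\sum_{\mathbf j\ne0}c^{\mathbf k-\mathbf j}w_{\mathbf j},\qquad \|w_{\mathbf j}\|\le(C|\mathbf k|/r)^{|\mathbf j|}.\tag{3.5}$$
This holds in any fixed exponentially weighted norm on words, since a $j$-fold commutator has norm at most $(C/r)^jj!$. Suppose we maximize $|\phi(c^{\mathbf k}w)|$ times a weight with Lipschitz logarithm, and the maximum has $|\mathbf k|=O(T)$. At that maximum the sum in (3.5) has relative size $o(1)$.

Let $g_\tau$ be the $q$-exponential of the adjoint action of $\tau\mathsf f/(v-v^{-1})$. It preserves $\phi$. For a weight vector $a$ it satisfies $g_\tau(ab)=g_\tau(a)g_{\lambda\tau}(b)$, where $|\lambda|=1$, and $\lambda=1$ in weight zero. In particular $g_\tau^{\pm1}$ costs at most $C^{|w|}$ on a word $w$.

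Let $c_a$ run over the corner elements. Classically $g_\tau(c_a)=c_a+\tau c_a'$, where $\pm c_a'$ is an off-diagonal entry of the same unimodular matrix. So for a large finite set of values $\tau$, the products $d_\tau=\prod_ag_\tau(c_a)$ have no common zero. Hence $1=\sum d_\tau b_\tau+O(1/r)$ for fixed $b_\tau\in\mathcal G$.

List all the $g_\tau(c_a)$, grouped by $\tau$, and put $T'=2C_2T$. Maximize with the weight
$$\Lambda_1^{\sum_\tau\min(T',\,\min_ak_{\tau,a})}R_1^{-|\mathbf k|-|w|},$$
taking first $R_1$ and then $\Lambda_1$ large. At the maximum $|\mathbf k|+|w|=O(T)$. Some group must have all exponents at least $T'$. Otherwise, inserting $\sum d_\tau b_\tau$ and using (3.5) would bound the maximum by $C/\Lambda_1+o(1)$ times itself.

Move the preceding groups around the closed braid and apply $g_\tau^{-1}$. We obtain
$$\Big|\phi\Big(\prod_ac_a^{k_a}\cdot w\Big)\Big|\ge e^{-CT}|\phi(1)|,\qquad T'\le k_a\le CT,\quad |w|\le CT.$$

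Finally use the standard list, both for $c^{\mathbf k}$ and as the alphabet for $w$. Maximize with the weight
$$\Lambda_2^{\sum_{\rm corners}\min(k_a,T')}R_2^{-|\mathbf k|}(2R_2)^{-|w|},$$
taking first $R_2$ and then $\Lambda_2$ large. The preceding inequality forces all corner exponents to be at least $T'/2$. The word $w$ is empty, since moving its first letter into place would multiply the weighted value by at least $2-o(1)$. This proves (b). ∎

### 3C Comparing two levels

Fix an even integer $\Delta$ and put $r'=r+2\Delta$. Primes refer to level $r'$, and $[t]$ is the least nonnegative residue at the relevant level. For integers $t,t'$ put
$$n=t'-t,\qquad P=t'-tr'/r.$$

**Lemma 3.5.** *There are functions $G_r,\widetilde G_r$ of $(P,n)\in\mathbb C\times\mathbb Z/\Delta$ that are entire in $P$, bounded by $Ce^{|P|^3}$, and locally uniformly convergent as $r\to\infty$. They have the following properties.*

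*(a) If $\lfloor t/r\rfloor\ne\lfloor t'/r'\rfloor$, both vanish. Otherwise $G_r\,(q')_{[t']}=\widetilde G_r\,(q)_{[t]}$.*

*(b) Put $Z=e^{2\pi i(n-P)/\Delta}$. If $Z\neq1$ or $P=0$, the limits are nonzero and*
$$\log|\widetilde G/G|=\mathrm{Re}\,P\,\log|1-Z|-\tfrac{\Delta}{2\pi}D(Z),$$
*where the first term is zero if $P=0$.*

*Proof.* First take $r'=r+2$ and $\omega=r'/r$. Faddeev's quantum dilogarithm, shifted and normalized, is a meromorphic function with $\Phi(0)=1$ and
$$\Phi(P+1)=(1-e^{-2\pi i(P+1)/\omega})\Phi(P),\qquad\Phi(P+\omega)=(1-e^{-2\pi iP})\Phi(P).$$
It is the exponential of a quadratic polynomial times $\Gamma_2(P+1)/\Gamma_2(\omega-P)$, with double gamma functions of periods $1,\omega$. When the floors agree, the functional equations give $\Phi(P)=(q')_{[t']}/(q)_{[t]}$.

Put $G_r=(\Gamma_2(P+1)\Gamma_2(\omega-P))^{-2}$ and $\widetilde G_r=G_r\Phi$. When the floors differ, $P$ lies in $\omega+\mathbb N+\omega\mathbb N$ or in $-1-\mathbb N-\omega\mathbb N$, so both functions vanish. The Weierstrass product for $1/\Gamma_2$ gives the bound and the convergence. At $\omega=1$,
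$$\log\Phi=P\log(1-Z)-\tfrac1{2\pi i}\big(\mathrm{Li}_2(Z)-\pi^2/6\big),$$
which gives (b).

In general, multiply these functions for the successive integers $t+\lfloor in/\Delta\rfloor$ at the levels $r+2i$. Their arguments $P^{(i)}$ are affine functions of $P$ depending on $n\bmod\Delta$. In the limit they sum to $P$ and satisfy $e^{-2\pi iP^{(i)}}=Z$. They all vanish if $Z=1$ and $P=0$. ∎

### 3D Proof of Theorem 3.1

Conservation of weight is a system of incidence equations on a graph. So the states for an insertion $u$ of degree $O(T)$ are parametrized by $t\in(\mathbb Z/r)^m$, consisting of the spins and some of the weights. Set aside $F$ and the powers of $x_i$. By (3.1), the summand is then
$$a_r(t)=\epsilon\,(-1)^{\ell_0(t)}v^{Q(t)+L_0(t)}\prod_{i\ge1}(q)_{[L_i(t)]}^{\epsilon_i}.\tag{3.6}$$
Here $Q$ has an integral symmetric matrix, $\epsilon_i=\pm1$, and $L_i=\ell_i+O(T)$ for $i\geq 1$. The form $Q$ and the integral linear forms $\ell_i$ depend only on the diagram. The form $L_0$ has linear coefficients $O(T)$ and constant term $O(T^2)$. The factor $\epsilon\in\{0,\pm1\}$ depends only on the integers $\lfloor L_i(t)/r\rfloor$.

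Choose $\Delta$ so divisible that the following holds for every subfamily of the $\ell_i$. If $\ell_i(y)\in\mathbb Z$ for all its members, then some $n\in\mathbb Z^m$ satisfies $\ell_i(n)=\Delta\ell_i(y)$ for all of them.

**Step 1: limit functionals.** Choose $\xi'>\xi$ and arbitrarily large $r_*$ with $\mathcal M_{r_*}\ge e^{\xi'r_*}$. Put $T=\lfloor r_*/\sqrt{\log r_*}\rfloor$. For $\theta r_*\le r\le r_*$ define
$$\mathcal N_r=\max_{F,\ \mathrm{dist}(u,\mathcal K)\le T}e^{-\Lambda\,\mathrm{dist}(u,\mathcal K)}|I_r(u,F)|/\|F\|.$$
Choose $r_1\equiv r_*\pmod{2\Delta}$ maximizing $e^{-\xi r}\mathcal N_r$. If $\theta$ is small, (3.2) and Lemma 3.4(b) give $r_1\ge2\theta r_*$ and $\mathcal N_{r_1}\ge1$.

Let $(u,F)$ attain $\mathcal N_{r_1}$. For $\Lambda$ large, Lemma 3.4 gives $\mathrm{dist}(u,\mathcal K)\le T/2$. Pass to a subsequence on which $k_j/r_1\to s_j$.

Shift the exponents of $(u,F)$ by a fixed amount, evaluate at level $r_1-2\Delta i$, and divide by $I_{r_1}(u,F)$. A diagonal limit gives functionals $\phi_i$, for $i\ge0$, on a commutative weighted $\ell^1$ algebra $\mathfrak B$.

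The generators of $\mathfrak B$ are the $z_i^{\pm1},x_i,\mathsf K^{\pm1},\mathsf e,\mathsf f$, of weight $e^\Lambda$, and the $p_j$, of weight $e^{\omega_j'(s_j)}$. When $s_j>0$ we also include $p_j^{-1}$, with the reciprocal weight. The maximal choices give
$$\phi_0(1)=1,\qquad\|\phi_i\|\le e^{-2\Delta i\,\xi_0},\qquad \xi_0=\xi-\sum_j\big(s_j\omega_j'(s_j)-\omega_j(s_j)\big).\tag{3.7}$$
Left and right multiplication of $u$ by a generator differ from the corresponding exponent shift by $O(T/r)$. Both therefore become multiplication in $\mathfrak B$.

**Step 2: a recurrence.** Apply the notation of 3C to vectors. The ratio of the Gaussian factors in (3.6) is
$$v'^{\,Q(t')}/v^{Q(t)}=\exp\big(\pi i(Q(n)-Q(P))/\Delta+2\pi iQ(P)/r'\big),$$
which depends only on $P$ and $n\bmod\Delta$. The ratio for $L_0$ tends to 1. For $L_i$, the arguments in Lemma 3.5 are $\ell_i(P)+O(T/r)$ and $\ell_i(n)$.

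Multiplying these factors gives entire functions $\mathbf G,\widetilde{\mathbf G}$ with
$$\mathbf G(P,n)\,a_{r'}(t')=\widetilde{\mathbf G}(P,n)\,a_r(t)\qquad\text{for all }t,t'\in\mathbb Z^m.$$
Multiply this identity by the polynomial part of the summand, evaluated at $t'$, and by a test function
$$\beta=\mathbf 1_{n\equiv n^0\ (\Delta)}\exp\Big(-\sum P_i^4-\lambda\sum(P_i-P_i^0)^2\Big).$$
Sum over pairs $(t,t')$ modulo $(r,r')\mathbb Z^m$. On the left, summation over $t$ gives a Laurent series in $q'^{\,t'}$. On the right, substitute $z_i'=z_i\exp(4\pi iP_i/r'+O(r^{-2}))$, expand each $p_j(z')^{k_j}$ binomially about $p_j(z)$, and sum over $t'$. Both sides become series in exponent shifts of $(u,F)$.

For $2\le S\le r^c$, Cauchy's estimate on strips of width $O(\log S)$ gives
$$\sum|\text{coefficient}|\cdot S^{|\text{shift}|}\le\exp(S^C).$$
Here the binomial expansion contributes at most $\exp(S^C(1+|P|))$, and the quartic term in $\beta$ dominates.

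Take $S$ to be a small power of $r$. The shifts larger than $T/3$ then contribute at most $e^{Cr-cT\log r}=o(1)$, by (3.2). The other shifts are controlled by $\mathcal N_r$, and dominated convergence gives
$$\phi_i(\Theta'_\beta b)=\phi_{i+1}(\Theta_\beta b)\qquad(b\in\mathfrak B),\tag{3.8}$$
where
$$\Theta_\beta'=\sum_n\beta\mathbf G,\qquad\Theta_\beta=\sum_n\beta\widetilde{\mathbf G}\,e^{4\pi i\sum P_i\zeta_i},\qquad\zeta_i=(z_i-z_i^{-1})\sigma_i.$$
In these sums $P=n-\Delta y$, where $e^{2\pi iy}$ denotes the variables $q^t$ of $\mathfrak B$.

**Step 3: a point of the spectrum.** Call $n$ *admissible* for $y$ if $\ell_i(P)=0$ whenever $\ell_i(y)\in\mathbb Z$. Admissible vectors exist by the choice of $\Delta$, and $\mathbf G\ne0$ at them. Letting $\lambda\to\infty$ isolates any one term of the sums above. So the $\Theta'_\beta$ have no common zero on the spectrum of $\mathfrak B$.

Write $1=\sum\Theta'_\beta b_\beta$ and put $\Theta=\sum\Theta_\beta b_\beta$. Let $\mathfrak J$ be the largest ideal killed by all $\phi_i$ with $i\ge1$. By (3.8),
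$$\phi_i(\Theta^i)=1,\qquad\Theta_\beta-\Theta\Theta'_\beta\in\mathfrak J.$$
By (3.7) and the spectral radius formula, some character of $\mathfrak B/\mathfrak J$ has $|\Theta|\ge e^{2\Delta\xi_0}$. We evaluate everything at this character. Property 1 follows from the weights.

Isolating a term shows that $\Theta=(\widetilde{\mathbf G}/\mathbf G)e^{4\pi i\sum P_i\zeta_i}$ for every admissible $n$. By Lemma 3.5(b),
$$\frac{\log|\Theta|}{2\Delta}=-\frac1{4\pi}\sum_i\epsilon_iD(e^{2\pi i\ell_i(y)})-\sum_i\log|z_i|\,\mathrm{Re}\,\zeta_i+\mathsf l(\mathrm{Re}\,P)\tag{3.9}$$
for a linear form $\mathsf l$. The left side does not depend on $n$, so $\mathsf l$ kills differences of admissible vectors. These differences span a space containing $\mathrm{Re}\,P$. The last term therefore vanishes.

**Step 4: the connection.** Superimpose a fixed spin $\frac12$ tangle on the diagram. By (3.1), its passages under and over $L$ contribute in the limit the matrices
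$$\mathsf D\begin{pmatrix}1&0\\ \mathsf e&1\end{pmatrix},\qquad \mathsf D\begin{pmatrix}1&\mathsf f\\0&1\end{pmatrix},\qquad\mathsf D=\mathrm{diag}(\mathsf K^{1/2},\mathsf K^{-1/2}),$$
or their inverses. Along loops and based arcs the square roots cancel, by conservation of weight.

Reidemeister moves away from the sites are exact. A move across a site exchanges left and right multiplication, or replaces $u$ by its coproduct. Both changes are $O(T/r)$. At our character these matrices are therefore the transports of a twisted flat connection $\chi$ on the exterior of $L$.

A strand along the surgery longitude of $L_i$ can be slid across the filling torus, because the site part of $u$ lies in $\mathcal G$. In doing so it crosses the core once. By (3.4), this multiplies $F$ in the limit by $\exp(\pm2\pi i\sigma_i(\mathsf w-\mathsf w^{-1}))$.

The part of $u$ that depends on $z_i$ has degree $O(T)$. After symmetrization its $x_i$-derivative has relative norm $O(T)$, so it contributes $o(1)$. This proves property 2. It also shows that $\chi$ extends over the filled components, where $\sigma_i=0$.

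**Step 5: the volume.** In the dilogarithm sum of (3.9), the terms from insertions and quantum dimensions cancel in pairs. At a crossing, let $\mathsf K_a,\mathsf K_a'$ be the incoming and outgoing values. With $Z=\mathsf K_1'/\mathsf K_1=\mathsf K_2/\mathsf K_2'$, the crossing contributes
$$D(Z)+D(z_1/\mathsf K_1')+D(\mathsf K_1/z_1)+D(z_2\mathsf K_2')+D(1/(z_2\mathsf K_2)).\tag{3.10}$$

The lower triangular transports fix $0$, and the upper ones fix $\infty$. Place these points at the poles below and above the diagram. At each cusp take a peripheral eigenline with meridian eigenvalue $z^{-1}$.

In the decomposition of [Thu99], each crossing carries an octahedron. Its vertices are two cusp points, two lifts $N,N'$ of the upper pole, and two lifts $S,S'$ of the lower pole. It consists of $(N,N',S,S')$, two more tetrahedra around $NN'$, and two more around $SS'$.

In (3.3), the eigenline is $(\mathsf K/z-1)/\mathsf e$, and the second lifts of the poles are $-1/\mathsf e$ and $\mathsf{fK}$. So the side tetrahedra have shapes $(z/\mathsf K)^{\pm1}$ at $NN'$ and $(z\mathsf K)^{\pm1}$ at $SS'$. The three shapes around each of these edges have product 1. Hence (3.10) is the volume of the octahedron, up to one universal sign, which we absorb into the orientation of $\mathbb H^3$.

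This computation holds for a generic conjugate of $\chi$; a strand with central meridian contributes zero on both sides. The dilogarithm sum is continuous, and $\mathrm{vol}(\chi)$ is invariant under conjugation. So the sum equals $\mathrm{vol}(\chi)$ in all cases, and (3.9) gives property 3. ∎

## 4 Volume inequalities

### 4A Smearing with boundary

We use a form of Gromov–Thurston smearing with bounded boundary error. Let $Q=\mathbb H^3/\Gamma$ be a hyperbolic manifold and $\chi$ a representation of $\Gamma$. The action of $\Gamma$ on $S^2$ is amenable, so there is a measurable equivariant map $\varphi:S^2\to\mathrm{Prob}(S^2)$.

Put $\mathsf v=\mathrm{vol}\circ\varphi^{\times4}$. Let $\theta(x)\in[-1,1]$ be the mean of $\mathsf v/v_3$ over the positive regular ideal tetrahedra centered at $x$. Let $\mathsf m_x$ be the visual measure, and put $\nu_x=\int\varphi\,d\mathsf m_x$.

**Lemma 4.1.** *The volume of a piecewise smooth 3-chain $Z$, computed with the measures $\nu_x$, is $\int_Z\theta+b(\partial Z)$. For a triangle $\sigma$, the term $b(\sigma)$ is the integral of $\mathsf v$ against a measure independent of $\chi$. This measure lives on distinct quadruples and has absolutely continuous marginals. Its mass is bounded in terms of the area and edge lengths of $\sigma$.*

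*Proof.* Place the regular ideal tessellation in a Haar random position; its symmetry group is a lattice. For a $k$-simplex $\sigma$, let $\Phi(\sigma)$ be the expectation of $\sum_\tau(\sigma\cdot\tau^*)\tau$. The sum runs over the $k$-simplices of the tessellation, and $\tau^*$ is the dual cell.

This is an equivariant chain map to alternating measures on $(S^2)^{k+1}$. By the kinematic formula, $\Phi(\sigma)$ has mass at most $C\,\mathrm{vol}_k(\sigma)$. Also $\mathsf v(\Phi Z)=\int_Z\theta$.

The chain map $\Psi(\sigma)=\mathsf m_{x_0}\otimes\dots\otimes\mathsf m_{x_k}$ agrees with $\Phi$ on points. The formula
$$\mathsf h\sigma=\mathsf m_{x_0}\otimes(\Psi\sigma-\Phi\sigma-\mathsf h\partial\sigma)$$
defines a chain homotopy inductively. Take $b=\mathsf v\circ\mathsf h$. ∎

Applying this to the region in (V2) gives the following.

**Corollary 4.2.** *Every representation of the mapping cylinder of $\psi$ has volume at most $V_R(\psi X,X)+C$, with $C$ independent of $\psi$.*

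### 4B Orbits of a pseudo-Anosov class

Let $\chi_f\in\mathcal X$ be the holonomy of the fiber of $M_f$, oriented to have positive volume. It is a smooth point and a hyperbolic fixed point of $f$ [Kap98]. On a small neighborhood $U_0$, decorate characters by a smoothly chosen point of $\mathbb H^3$. Elsewhere the decorations are arbitrary.

Define the *excess* $E_n(\chi)$ as the volume of $n$ consecutive mapping cylinders of $f$, minus $n\mathbf V$.

**Lemma 4.3.** *Let $U$ be a small neighborhood of $\chi_f$.*

*(a) $E_n(\chi)\le C$.*

*(b) For each $\alpha>0$ there is $\delta>0$ such that $E_n(\chi)\le-\delta n$ whenever $n$ is large and at least $\alpha n$ of the points $f^i\chi$, $0\le i\le n$, lie outside $U$.*

*(c) There are $\delta_0>0$ and a neighborhood $U_1$ of $\chi_f$ such that $E_n\le-\delta_0$ for every orbit segment that leaves $U$ and has both ends in $U_1$.*

*Proof.* Apply Lemma 4.1 to $n$ fundamental domains $Z_n$ in the infinite cyclic cover of $M_f$. Subtracting the same identity for $\chi_f$ gives
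$$E_n(\chi)=-\int_{Z_n}(1-\theta)+b_0+b_n,\tag{4.1}$$
with bounded end terms. This proves (a).

Moreover $b_i\to0$ as $f^i\chi\to\chi_f$. By weak compactness, it suffices to show that the only boundary map for $\chi_f$ is $\varphi(\xi)=\delta_\xi$. Suppose that $\varphi(\xi)$ has mass away from $\xi$ for a set of $\xi$ of positive measure. Project that mass to each geodesic ending at $\xi$ and take a median. This equivariantly selects one point on almost every such geodesic, which contradicts recurrence of the geodesic flow on an infinite cyclic cover.

(b) Suppose $E_n/n\to0$ along a sequence. Average $\mathsf v$ over the frames above $Z_n$. The averages are cocycles that are asymptotically $PSL_2(\mathbb C)$-invariant. By Bloch's theorem [Blo00], every weak limit is a multiple of $\mathrm{vol}$.

The convergence is pointwise on distinct quadruples. To see this, cone the quadruple from a random point and translate it by a random element of a compact set. The four resulting terms have absolutely continuous laws. On regular quadruples the limit is $v_3$, by (4.1). So the multiple is 1.

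Now choose a random frame over $Z_n$, and sample images under $\varphi$ independently. With probability tending to 1, a regular tetrahedron has nearly regular image. By successive reflections, cross-ratios among the vertices of a fixed tessellation are preserved in the limit.

These vertices are dense. Any further point forms an almost regular tetrahedron with three of them, and the image of that tetrahedron has almost maximal expected volume. So all cross-ratios are preserved in probability.

It follows that, for all but $o(n)$ indices $i$, the boundary map of $f^i\chi$ is close in measure to a Möbius map. By equivariance, $f^i\chi$ is then close to $\chi_f$. This proves (b).

(c) Otherwise there are segments leaving $U$ whose ends tend to $\chi_f$ and for which $\int(1-\theta)\to0$. Center them at their first exit from $U$, and take a limit $\chi\ne\chi_f$. Both ends recede to infinity, since the orbit of $\chi$ does not contain $\chi_f$.

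By (4.1), finite segments of this orbit have bounded excess, and the excess tends to 0 as both ends approach $\chi_f$. By (b), such ends occur arbitrarily far in both directions. Thus $\theta\equiv1$ for $\chi$.

Its boundary map therefore takes Dirac values and sends almost every regular tetrahedron to a regular one. Such a map is Möbius [BBI13]. Hence $\chi=\chi_f$, a contradiction. ∎

### 4C Orbits with insertions

Let $\Gamma_1,\dots,\Gamma_s$ generate the even skein algebra, and put $y_j=\Gamma_j-\Gamma_j(\chi_f)$. A *slot* is the stack of all components of these multicurves, in order. It carries the $x_i$ with $e^{\omega'}=R$, and the $y_j$ with
$$e^{\omega'(s)}=\min\big(R,\ \kappa\sqrt{\max(s,\tau)}\big).$$
A *step* consists of $N$ mapping cylinders of $f$ followed by a slot.

**Proposition 4.4.** *There are $N,R,\kappa,C$ such that, for all $n$ and all $\tau>0$, any connection on $n$ consecutive steps with properties 1 and 2 of Theorem 3.1 satisfies*
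$$\mathrm{vol}+4\pi\sum\varepsilon_j\le nN\mathbf V+C.$$

*Proof.* Define the excess of a sequence of steps by including the terms $4\pi\varepsilon_j$. Suppose $s_j>0$. If $|p_j|=R$, Remark 3.2 gives $\varepsilon_j\le R^2/\kappa^2$. Otherwise $p_j=y_j$ and $s_j\le|y_j|^2/\kappa^2$. Since all $|x_i|\le R$, we then have $\varepsilon_j\le C_R|y_j|/\kappa^2$. For $\kappa$ large in terms of $R$, a slot thus contributes at most a universal constant.

Call a step *tame* if its input character lies in the compact set $\bigcup_{0\le i\le N}f^{-i}\overline U_0$. By Lemma 4.3(b), the other steps have arbitrarily negative excess once $N$ is large. It therefore suffices to bound the excess of a run of tame steps by a constant independent of $N$.

Choose $R$ larger than all $|p_j|$ near the $f^N$-image of this compact set. Let $\mathsf d$ be the distance of a tame input from $\chi_f$. Proceeding through the slot, we find that no $|p_j|$ equals $R$, and that each twist in property 2 has size $O(\mathsf d/\kappa^2)$.

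The output is thus within $O(\mathsf d/\kappa^2)$ of the $f^N$-image of the input. Decorated by the same point on both sides, the slot contributes $O(\mathsf d/\kappa^2)$. This is because volume is Lipschitz in the finite vertices and vanishes for zero twist.

By hyperbolicity there is a neighborhood $U$ of $\chi_f$ with the following property for large $\kappa$. Whenever the inputs $i,\dots,j$ lie in $U$,
$$\mathsf d_l\le C(\vartheta^{l-i}+\vartheta^{j-l}),\qquad\text{with }\vartheta<1\text{ fixed}.$$
Each such step has excess $O(\mathsf d_l)$. Take $U_1$ and $\delta_0\le1$ from Lemma 4.3(c), applied to a smaller neighborhood.

Choose $N_1$ so that trimming $N_1$ steps from each end of a stay in $U$ leaves a middle part well inside $U_1$, with excess at most $\delta_0/4$. Remove all these middle parts. The remaining pieces leave $U$ at least once in every $2N_1+2$ steps. Except for the first and the last, they have both ends in $U_1$ and do leave $U$.

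Choose $N_2$ so that true orbits with between $N_2$ and $2N_2$ steps and such frequent exits have very negative excess, using Lemma 4.3(b). Finally take $\kappa$ so large that tame runs of at most $2N_2$ steps are uniformly close to true orbits. Their excesses then agree with those of the true orbits within $\delta_0/4$ if the ends lie in $U_0$, and within a universal constant otherwise.

Subdivide the long pieces. Parts (b) and (c) of Lemma 4.3 show that each interior piece has excess at most $-\delta_0/2$, which pays for an adjacent middle part. Part (a) bounds the first and last pieces. ∎

## 5 Norms of quantum representations

### 5A Upper bounds

Fix $N$ as in Proposition 4.4, and put $B=e^{-rN\mathbf V/4\pi}\rho_r(f)^N$.

**Proposition 5.1.** *(a) For all $\psi$, with $C$ independent of $\psi$,*
$$\limsup_r\frac{4\pi}r\log\|\rho_r(\psi)\|\le V_R(\psi X,X)+C.$$

*(b) There are Hilbert norms $|\cdot|$ on $V_r$, within a factor $e^{O(r)}$ of $\|\cdot\|$, such that every word $w$ in the $y_i$ of length $0\le j\le cr$ satisfies*
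$$|Bw|\le e^{o(r)}\big(C\sqrt{j/r}\big)^j.\tag{5.1}$$

*Proof.* Put the stack of Lemma 2.2 next to each handlebody, with $e^{\omega'}=4$. Theorem 3.1 then bounds all matrix entries, at a cost $e^{O(r)}$ independent of what lies between the two stacks. These stacks and $\mathcal A$ contribute bounded volume and nonpositive terms $\varepsilon_j$. Corollary 4.2 gives (a).

For (b), place $n$ steps between the stacks. The slot weights satisfy $e^{r\omega(k/r)}\le e^{\tau r}(\kappa\sqrt{k/r})^k$, and $\tau$ is arbitrary. Consider the operators
$$\big(\kappa\sqrt{|k|/r}\big)^{-|k|}\,By_1^{k_1}\cdots y_s^{k_s},\qquad0\le|k|\le r.$$
By Proposition 4.4, for each $n$ and all large $r$, every product $S_1\cdots S_n$ of them has norm at most $e^{Cr}$, with $C$ independent of $n$. This therefore holds for all $n\le n_r$, where $n_r\to\infty$ slowly. Define
$$|x|=\sup_{n\ge0,\,S_i}e^{-Cnr/n_r}\|S_1\cdots S_nx\|.$$
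Each $S_i$ now has norm $e^{o(r)}$. John's theorem makes the norm Hilbertian at polynomial cost.

Finally, sort $w$ using (2.1) and Lemma 2.1, giving each letter the weight $C\sqrt{j/r}$. Heights never increase, so all resulting words have length $O(j)$. This gives (5.1). ∎

### 5B The lower bound

Let $\Gamma$ be the level 3 subgroup of $\mathrm{Mod}(\Sigma)$.

**Proposition 5.2.** *Along any infinite set of levels there is a constant $C$ such that, whenever $f^n\in\Gamma$ and $n\geq 1$,*
$$\limsup_r\frac{4\pi}r\log\|\rho_r(f^n)\|\ge n\mathbf V-C.$$

The $(2,r)$ Virasoro minimal model is a strongly rational vertex algebra. Its central charge and conformal weights are
$$c_r=1-\frac{3(r-2)^2}{r},\qquad h_s=\frac{(r-2s)^2-(r-2)^2}{8r}\ \ge\ \frac{c_r-1}{24}.$$
We use two results about strongly rational vertex algebras.

- Conformal blocks form a vector bundle on $\overline{\mathcal M}_g$. It has a logarithmic projectively flat connection with anomaly $\frac{c_r}2\lambda$, where $\lambda$ is the Hodge line bundle. The sewing exponents at nodes are the conformal weights [DGT21, DGT24].
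- Its monodromy is the Reshetikhin–Turaev representation of the resulting modular category [DW25].

Here that category is generated by a self-dual object whose square has two summands. It is thus a Temperley–Lieb quotient, with Kauffman parameter $a$. The twists give $a^6=e^{4\pi ih_2}$ and $a^8=e^{2\pi ih_3}$, so $a^2=e^{2\pi i/r}$. The monodromy is therefore $\rho_r$, up to a convention of complex conjugation.

Evaluation on the vacuum sends $x\in V_r$ to a holomorphic section $\mathcal F_x$ of $\lambda^{c_r/2}$ over Teichmüller space. By factorization this map is nonzero. It is equivariant up to scalars, and these have modulus 1 because $H_1(\mathrm{Mod}(\Sigma))$ is finite.

Let $\delta$ be the boundary divisor. The bundle $12\lambda-\delta$ has a continuous metric of curvature $\omega_{WP}/2\pi^2$ [Wol85]. Using it, set
$$u_r=\frac{4\pi}r\log\sup_{\|x\|\le1}\|\mathcal F_x\|.$$
The Poincaré–Lelong formula gives
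$$i\partial\bar\partial u_r\ \ge\ \frac{4\pi}{r}\cdot\pi\cdot\frac{|c_r|}{24}\cdot\frac{\omega_{WP}}{2\pi^2}=\Big(\frac14-o(1)\Big)\omega_{WP}.\tag{5.2}$$
The limiting constant is the one in (V1).

*Proof of Proposition 5.2.* By the Lefschetz theorem, the level 3 moduli space contains a smooth algebraic curve whose fundamental group surjects onto $\Gamma$. Choose it through a very general point, so that no $u_r$ is identically $-\infty$ on it. Its universal cover is covered by translates of a compact set $\mathsf D$ and by horodiscs. Normalize $\sup_{\mathsf D}u_r=0$.

Let $t$ be a coordinate at a puncture, where the curve meets $\delta$ with multiplicity $m$. By the bound on $h_s$, the function $\log\|\mathcal F_x\|+\frac m{24}\log|t|$ is subharmonic and bounded above on the horodisc. It is therefore bounded by its supremum on the horocycle. The local monodromy is a multitwist, and all its powers have norm $e^{O(r)}$.

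Thus $u_r\le\frac{4\pi}r\log\|\rho_r(\gamma)\|+C$ on $\gamma\mathsf D$ and on the adjacent horodiscs. Pass to a subsequence on which $u_r\to u\not\equiv-\infty$ in $L^1_{\rm loc}$. Along it, put
$$\ell(\psi)=\limsup\frac{4\pi}r\log\|\rho_r(\psi)\|.$$

The horodiscs have bounded Weil–Petersson diameter. By (V1), (5.2) and Proposition 5.1(a), the function $w=u-V_R(\cdot,X)$ is subharmonic and bounded above.

Its supremum on a horodisc equals its supremum on the horocycle. So there are deck transformations $\gamma_k$ with $\sup_{\gamma_k\mathsf D}w\to\sup w$. By the maximum principle, $w\circ\gamma_k\to\sup w$ in $L^1_{\rm loc}$. Hence, for every $\psi\in\Gamma$ and all large $k$,
$$\ell(\gamma_k\psi)\ge V_R(\gamma_k\psi X,X)-C,$$
with $C$ independent of $\psi$. Put $Y=(\gamma_k\psi)^{-1}X$. Subadditivity of $\ell$ and Proposition 5.1(a) give
$$\ell(f^n)\ge\ell(\gamma_k\psi f^n)-\ell(\gamma_k\psi)\ge V_R(f^nX,Y)-V_R(X,Y)-C.\tag{5.3}$$

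We may assume that $\gamma_k^{-1}X$ converges in Thurston's compactification. Choose $\psi_0\in\Gamma$ whose inverse moves the limit off the attracting point of $f$. Taking $\psi=\psi_0f^j\in\Gamma$ and then $k$ large, we can make $Y$ tend to the repelling lamination of $f$.

For any such sequence, $Q(X',Y)$ converges to the unique degenerate group in the Bers slice of $X'$ with that ending lamination [Bro01, BCM12]. By (V1), the difference of volumes in (5.3) has a limit independent of the sequence. Taking $Y=f^{-j}X$ and using (V3), we see that this limit is $n\mathbf V$. ∎

## 6 From norms to traces

**Theorem 6.1.** *For every pseudo-Anosov $f\in\mathrm{Mod}(\Sigma)$ there is an integer $n_0$ such that*
$$\lim_{r\to\infty}\frac{4\pi}{r}\log \mathrm{sr}\,\rho_r(f)=\lim_{r\to\infty}\ \max_{1\le n\le n_0}\frac{2\pi}{nr}\log TV_r(M_{f^n})=\mathrm{Vol}(M_f).$$

We use the norms of Proposition 5.1(b). A sequence is *moderate* if it is at most $e^{o(r)}$, and *negligible* if it is at most $e^{-\delta r}$ for some $\delta>0$. Let $\psi$ be the automorphism of the even skein algebra with $BuB^{-1}=\psi(u)$.

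Change the letters $y_i$ linearly so that $y_1,\dots,y_{2d}$ form a basis of the cotangent space at $\chi_f$ and the others vanish in it. We may take $y_1,\dots,y_d$ to span the contracting space of $\psi$. The contracting and expanding spaces are Lagrangian, so we may take $y_{d+1},\dots,y_{2d}$ to be the dual basis of the expanding space.

Give each letter degree 1 and give $h$ degree 2. Each $y_i$ with $i>2d$ equals a combination of terms of degree at least 2. By flatness and smoothness, the completion $\widehat{\mathcal S}$ at $\chi_f$ has topological basis $h^iy_1^{k_1}\cdots y_{2d}^{k_{2d}}$.

### 6A Local algebra

**Lemma 6.2.** *Fix $n\ge1$. If $\mathrm{tr}B^n$ is negligible, then $\mathrm{tr}(B^nw)$ is uniformly negligible for words of length at most $\epsilon r$, for some $\epsilon>0$.*

*Proof.* Take $\eta$ small and $k=\lfloor\epsilon r\rfloor$ with $\epsilon\ll\eta^2$. Put
$$\mathsf M=\max_{|w|\le2k}\eta^{-|w|}|\mathrm{tr}(B^nw)|.$$
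By hyperbolicity, each letter is a linear combination of the $y_j-\psi^{-n}(y_j)$, modulo terms of degree at least 2. Cyclicity gives
$$\mathrm{tr}\big(B^n(y_j-\psi^{-n}y_j)w'\big)=\mathrm{tr}(B^n[y_j,w']).$$
Apply this to the first letter of a word with $1\le|w|\le k$. Its weighted trace is at most $C(\eta+k/(r\eta^2))\mathsf M\le\mathsf M/2$. For $|w|>k$, the weighted trace is at most $e^{o(r)}2^{-k}$, by (5.1). So $\mathsf M$ is negligible. ∎

Call a noncommutative series in the $y_i$ and $h$ *convergent* if its coefficient sum in degree $j$ is at most $C^{j+1}$.

**Lemma 6.3.** *There are convergent series $a_i=y_i+\cdots$ and $b_i=y_{d+i}+\cdots$, for $1\le i\le d$, such that in $\widehat{\mathcal S}$*
$$[b_i,a_j]=h\delta_{ij},\qquad[a_i,a_j]=[b_i,b_j]=0.$$

*Proof.* Put $b_1=y_{d+1}$. The derivation $\partial=h^{-1}[b_1,\cdot]$ lifts to convergent series. On a small polydisc, Cauchy's estimate gives $\|\partial^ku\|\le C^{k+1}k!$.

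Since $\partial y_1=1+\cdots$, the contraction principle gives a convergent solution $a_1=y_1+\cdots$ of
$$\sum_k(-a_1)^k\partial^ky_1/k!=0.$$
Apply $\partial$ to this equation. It shows that $e=\partial a_1-1$ is a sum of multiples of $e$ by terms of positive degree. So $e=0$ in $\widehat{\mathcal S}$.

Put $\partial'=h^{-1}[\cdot,a_1]$. Apply the maps $u\mapsto\sum(-a_1)^k\partial^ku/k!$ and $u\mapsto\sum(-b_1)^k\partial'^ku/k!$ to the remaining coordinates. They then commute with $a_1$ and $b_1$, and their linear parts are unchanged. Continue by induction inside this commutant. ∎

**Lemma 6.4.** *Let $k\le\epsilon r$ and $\eta=C\sqrt{k/r}$, with $C$ large and then $\epsilon$ small. Let $\|u\|_k$ be the $\ell^1$ norm in which letters have weight $e\eta$ and $h$ has weight $4|h|$. If $u$ vanishes in $\widehat{\mathcal S}$, then its truncation at degree $k$ satisfies*
$$|Bu_{\le k}|\le e^{o(r)}2^{-k}\|u\|_k.$$

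*Proof.* Rewrite $u_{\le k}$ by sorting the letters and eliminating the $y_i$ with $i>2d$. Set aside all terms of degree greater than $k$. The process terminates, because each move raises the degree, raises the power of $h$, or removes an inversion.

Use the weights $\eta$ and $4|h|$ in Lemma 2.1, with $n=k$. Sorting does not increase that norm. Neither does elimination, which has relative weight $O(\eta+|h|/\eta)$. The initial norm is at most $\|u\|_k$.

The sorted part vanishes, by the basis of $\widehat{\mathcal S}$. The terms set aside have at most $k+C$ letters. By (5.1), each has operator norm at most $e^{o(r)}2^{-k}$ times its weight. ∎

### 6B Matrix units

For multi-indices with $j=|\mu|+|\nu|$, put
$$e_{\mu\nu}=h^{-j/2}a^\mu b^\nu/\sqrt{\mu!\,\nu!}.$$
These elements span a Weyl algebra. It acts on polynomials, with $h^{-1/2}a_i$ as the variables and $h^{-1/2}b_i$ as the derivatives.

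Take $k=\lfloor\epsilon r\rfloor$ and $l=\lfloor\epsilon_1k\rfloor$. For a Weyl element $e$, let $[e]\in\mathrm{End}(V_r)$ be obtained by truncating each series $a^\mu b^\nu$ at degree $k$. For $|\alpha|,|\beta|\le l$ define
$$E_{\beta\alpha}=\sum_{|\mu|\le l}(-1)^{|\mu|}\binom{\beta+\mu}{\mu}^{1/2}\binom{\alpha+\mu}{\mu}^{1/2}e_{\beta+\mu,\alpha+\mu}.$$
These act as matrix units on polynomials of degree at most $l$. Hence
$$E_{\beta\gamma'}E_{\gamma\alpha}-\delta_{\gamma\gamma'}E_{\beta\alpha}\qquad\text{and}\qquad\sum_\alpha E_{\alpha\alpha}-1\tag{6.1}$$
involve only terms $e_{\mu\nu}$ with $l<j\le8l$. Their coefficients are at most $C_4^l$, where $C_4\ge2$ depends only on $d$.

**Lemma 6.5.** *For suitable fixed $n,\epsilon,\epsilon_1$, the operators $Y_{\beta\alpha}=B^n[E_{\beta\alpha}]B^n$ are uniformly moderate. Up to uniformly negligible errors,*
$$\sum_\alpha Y_{\alpha\alpha}=B^{2n},\qquad B^n[E_{\beta\gamma'}][E_{\gamma\alpha}]B^n=\delta_{\gamma\gamma'}Y_{\beta\alpha}.\tag{6.2}$$
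*For every $\delta>0$, each $Y_{\beta\alpha}$ differs negligibly from some $B^nuB^n$, where $u$ has degree at most $\delta r$ and coefficient sum at most $e^{\delta r}$.*

*Proof.* The degree $i$ part of $a^\mu b^\nu$ has coefficient sum at most $C^j\eta_0^{j-i}$, for a fixed $\eta_0>0$. By (5.1), its contribution to $Be_{\mu\nu}$ has norm at most
$$e^{o(r)}\,(Ci/j)^{j/2}\big(C\sqrt{i/r}/\eta_0\big)^{i-j}.\tag{6.3}$$

Apply Lemma 6.4 to the normal ordering identity for two basis elements $e,e'$ of total degree $j\le8l$. Use (6.3) for the terms of degree between $k$ and $2k$. This gives
$$|B([e][e']-[ee'])|\le e^{o(r)}2^{-k}(Ck/j)^{j/2}\le e^{o(r)}2^{-k/2},\tag{6.4}$$
provided $\epsilon_1$ is small.

Let $\theta=1/(4C_4)$. Choose $n$ so large that $\psi^{n-1}(a_i)$ and $\psi^{-n}(b_i)$ have very small linear parts. Here we represent these automorphisms by polynomial substitutions whose linear parts involve only $y_1,\dots,y_{2d}$.

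For the substituted series, the constant $C$ in the first factor of (6.3) becomes as small as we like, once $\eta_0$ is decreased. Then decrease $\epsilon$ and $\epsilon_1$, so that the truncation errors from substitution satisfy the bound in (6.4).

Factor $[e_{\mu\nu}]$ as $[e_{\mu0}][e_{0\nu}]$ using (6.4). Move the first factor left through $B^{n-1}$ and the second right through $B^n$. Each still has a $B$ on its left, so (6.3) gives
$$|B^n[e_{\mu\nu}]B^n|\le e^{o(r)}(\theta^{j}+2^{-k/2}),\qquad j\le8l.\tag{6.5}$$
The coefficient of a degree $j$ term of $E_{\beta\alpha}$ is at most $2^{j/2}$, so the $Y_{\beta\alpha}$ are moderate. Equations (6.1), (6.4) and (6.5) give (6.2).

For the last assertion, take $\epsilon'$ small. Discard the terms with $j>\epsilon_1\epsilon'r$, and truncate the others at degree $\epsilon'r$. By (6.5) and (6.3), the error is negligible. The remaining coefficient sum is at most $\exp(C\epsilon'\log(1/\epsilon')r)$. ∎

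*Proof of Theorem 6.1.* By (5.1), $B$ is moderate. Thus $\mathrm{sr}\,\rho_r(f)\le e^{r\mathbf V/4\pi+o(r)}$. Since $\dim V_r=O(r^d)$, this gives both upper bounds.

Let $\mathbf Y$ be the block matrix $(Y_{\beta\alpha})$, and let $J\ge cr^d$ be the number of multi-indices $\gamma$. By (6.2), $\mathbf Y\otimes I_J$ differs negligibly from a matrix that factors through $V_r$. Fix $m$ with $mJ>\dim V_r$ for all large $r$.

Each singular value of $\mathbf Y$ occurs $J$ times in $\mathbf Y\otimes I_J$, so all but the largest $m$ are negligible. Hence, up to negligible errors,
$$Y_{\beta\alpha}=S_\beta T_\alpha,$$
with moderate maps $T_\alpha:V_r\to\mathbb C^m$ and $S_\beta:\mathbb C^m\to V_r$.

Suppose that along a subsequence $\mathrm{tr}B^{2nj}$ is negligible for all $1\le j\le m^2$. In a product of $j$ operators $Y_{\beta\alpha}$, use the last assertion of Lemma 6.5 and move all the skein elements to the right. For small enough $\delta$, Lemma 6.2 shows that the product has negligible trace. The same then holds for products of at most $m^2$ matrices $T_\alpha S_\beta$.

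Along an ultrafilter, moderate scalar sequences modulo negligible ones form a field of characteristic zero. Over this field, consider the nonunital algebra generated by all sequences $T_\alpha S_\beta$. It consists of $m\times m$ matrices, so it is spanned by products of length at most $m^2$.

All its elements therefore have trace zero. They are thus nilpotent and simultaneously strictly triangular, so any product of $m$ of them vanishes. There are only polynomially many indices, so
$$B^{2n(m+1)}\approx\Big(\sum_\alpha S_\alpha T_\alpha\Big)^{m+1}$$
is negligible along a further subsequence.

For some $\delta>0$ and every multiple $j$ of $2n(m+1)$, we then have $\|B^j\|\le e^{(C-\delta j)r}$. This contradicts Proposition 5.2.

Thus $\max_{j\le m^2}|\mathrm{tr}B^{2nj}|\ge e^{-o(r)}$. This gives both lower bounds, with $n_0=2nNm^2$. ∎

## 7 Applications to the AMU conjecture

**Theorem 7.1.** *Conjecture 1.2 holds for every pseudo-Anosov class of $\Sigma$, at all large odd levels and every primitive $2r$-th root of unity.*

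*Proof.* By Theorem 6.1, $\mathrm{sr}\,\rho_r(f)>1$ for all large odd $r$. Since $|\det\rho_r(f)|=1$, no positive power of $\rho_r(f)$ is scalar. The projective representations at the other roots are Galois conjugates, so $f$ has infinite order in them too. ∎

The same conclusion holds, with trivial boundary colors, for any class on a surface with boundary that becomes pseudo-Anosov when the boundary is capped by discs.

**Corollary 7.2.** *Every closed hyperbolic 3-manifold has a finite cover $M$ with $\limsup_r\frac{2\pi}r\log TV_r(M)=\mathrm{Vol}(M)$.*

*Proof.* By Agol's theorem [Ago13], some finite cover is a mapping torus $M_f$. One value of $n$ attains the maximum in Theorem 6.1 for infinitely many $r$. Take $M=M_{f^n}$, whose volume is $n\,\mathrm{Vol}(M_f)$. ∎
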